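\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\bR{{\mathbb R}}
\def\bC{{\mathbb C}}
\def\cB{{\mathcal B}}
\def\cP{{\mathcal P}}
\def\cU{{\mathcal U}}
\def\cW{{\mathcal W}}
\def\ra{\rightarrow}
\def\eps{\varepsilon}
\def\Pic{{\rm Pic}}
\def\per{{\rm per}}
\def\Aff{{\rm Aff}}
\def\Res{{\rm Res}}
\def\dist{{\rm dist}}
\def\SO{{\rm SO}}

\title[Approximation by rational curves]{Approximating points of K3 surfaces by rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every complex projective K3 surface, each point and each tangent direction lies within $\eps$ of a rational curve of degree $O(\log 1/\eps)$. This rate is optimal. A single rational curve of degree $O(n\log 1/\eps)$ approximates any $n$ such data. The curves are obtained by smoothing large trees of rational curves, and Ratner's theorem is used to cancel the periods that obstruct the smoothing.
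\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a complex projective K3 surface and $f$ an ample divisor. A rational curve is an irreducible curve $R\subset S$ of geometric genus zero, and its degree is $R\cdot f$. Such curves exist by a theorem of Bogomolov and Mumford \cite{MM}. There are infinitely many on very general K3 surfaces \cite{Chen}, and on those with an elliptic fibration or an infinite automorphism group (see \cite{BT}). Bogomolov, Hassett and Tschinkel \cite{BHT} proved the same when $\Pic(S)$ is generated by a class of degree two. Li and Liedtke \cite{LL} extended their reduction argument to odd Picard rank, and Chen, Gounelas and Liedtke \cite{CGL} settled the remaining cases in characteristic zero.

Less is known about where these curves lie. Chen and Lewis \cite{CL} proved density in the classical topology for a residual set of polarized K3 surfaces, and for elliptic K3 surfaces with a non-torsion rational multisection. They expected it to hold in general. For elliptic K3 surfaces, Baltes \cite{Bal} proved that the tangent directions of rational curves are Zariski dense in the bundle $\bP(T_S)$ of tangent lines.

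We prove density in $\bP(T_S)$, in the classical topology and for every $S$, and determine its rate. Fix Riemannian metrics on $S$ and $\bP(T_S)$. The {\em lift} of a curve is the closure of the set of its tangent lines at smooth points.

\begin{theo}\label{thm:main}
Let $S$ be a complex projective K3 surface and $f$ an ample divisor. There are constants $C,c>0$ such that the following hold for all $n\ge 1$ and $0<\eps<1/2$.
\begin{itemize}
\item[(a)] For any $\xi_1,\dots,\xi_n\in\bP(T_S)$ there is a rational curve $R$ with
$$R\cdot f\le C\,n\log(1/\eps)$$
whose lift passes within $\eps$ of every $\xi_j$.
\item[(b)] If $n\le 1/\eps$, there are $n$ points of $S$ such that every rational curve passing within $\eps$ of all of them has degree at least $c\,n\log(1/\eps)$.
\end{itemize}
\end{theo}

\begin{coro}\label{coro:main}
Let $S(d)$ be the union of the rational curves of degree at most $d$. There are $C,c>0$ such that, for large $d$,
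$$e^{-Cd}\le \max_{x\in S}\dist(x,S(d))\le e^{-cd}.$$
For each nonempty open $U\subset S$ and large $d$, the number of these curves meeting $U$ is between $e^{cd}$ and $e^{Cd}$.
\end{coro}

As in \cite{MM} and \cite{BHT}, we deform a reducible curve from a special K3 surface $S_0$. Here the curve is a large tree made of copies of finitely many smooth rational curves. On a nearby, possibly non-algebraic, surface each node opens into a neck. The size of the neck is a period of the holomorphic two-form, and the gluing estimates do not depend on the size of the tree. Side branches at distance $k$ from a given component move it by an amount exponentially small in $k$. Choosing them successively, we gain a fixed factor of accuracy for a bounded cost in degree. The remaining obstruction is the total period. In \cite{BHT} the analogous obstruction is removed by adding the conjugate curve under an involution. We remove it by exhibiting $S$ as a small deformation of $S_0$ in several ways, and joining the resulting trees.

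Several ingredients come from elsewhere. The use of Ratner's theorem for periods, including generic horocycles, is due to Verbitsky \cite{Ver}. Xie and Zhao \cite{XZ} combine it with the three elliptic fibrations of a $(2,2,2)$ surface to construct Oka K3 surfaces, and our $S_0$ is of that kind. Fiberwise multiplication is used to spread rational curves in \cite{BT,CL}. Uniform estimates for opening many nodes appear in work of Traizet \cite{Tr}. The induction in Section~\ref{sect:aim} is modeled on the blenders of Bonatti and D\'{\i}az \cite{BD}.

\section{Guiding questions and examples}

How well can rational curves of bounded degree approximate? An elementary count sets the limit.

\begin{prop}\label{prop:count}
There is a constant $C$ such that $S$ has at most $e^{Cd}$ rational curves of degree at most $d$. For $\eps<1$, the $\eps$-neighborhood of each has volume at most $Cd\eps^2$.
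\end{prop}
\begin{proof}
We may assume that $f$ embeds $S$ in $\bP^l$, where it is cut out by equations of degree at most $q$. The $(l+1)$-tuples of binary forms of degree $d$ satisfying these equations form an algebraic subset of $\bC^{(l+1)(d+1)}$, again defined in degree at most $q$. By the B\'ezout inequality it has at most $q^{(l+1)(d+1)}$ irreducible components. Since $S$ is not uniruled, the tuples without common zero in one component all parametrize the same curve. This gives the first bound.

By Lelong's inequality, the curve has area at least a constant times $\eps^2$ in each ball of radius $\eps/2$ centered on it. It is therefore covered by $O(d\eps^{-2})$ balls of radius $\eps$, which gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Suppose that every $n$-tuple of points lies within $\eps$ of a rational curve of degree at most $d$. Comparing volumes in $S^n$ gives $1\le e^{Cd}(C'd\eps^2)^n$. If $C'd\le\eps^{-3/2}$, it follows that $Cd\ge \frac n2\log(1/\eps)$. Otherwise $C'd\ge n\eps^{-1/2}\ge n\log(1/\eps)$.
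\end{proof}

Corollary~\ref{coro:main} follows from Theorem~\ref{thm:main} with $n=1$ and Proposition~\ref{prop:count}. For the lower bound on the number of curves, note that the $e^{-cd}$-neighborhoods of those meeting $U$ cover a fixed ball in $U$.

\begin{exam}
Let $S$ be a K3 surface over any algebraically closed field of characteristic zero. It is defined over a subfield that embeds in $\bC$. Rational curves do not move, so their number in each degree is unchanged by extensions of algebraically closed fields. Thus the number of rational curves of degree at most $d$ grows exponentially. In particular we recover the main theorem of \cite{BHT}.
\end{exam}

\begin{rema}
Theorem~\ref{thm:main} gives a single $\eps$-dense rational curve of degree $O(\eps^{-4}\log 1/\eps)$, while Proposition~\ref{prop:count} only forces degree of order $\eps^{-2}$. We do not know the correct order. We do not treat jets of higher order, and the constant in (a) is not effective.
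\end{rema}

\section{Background results}

We use freely the Torelli theorems, the surjectivity of the period map and the basic theory of elliptic K3 surfaces \cite{Huy}. We also use Koebe's distortion theorem: a univalent function $w$ on a plane domain satisfies $|w''/w'|\le 4/\dist(\cdot,\text{boundary})$, and normalized univalent functions on a disc form a compact family.

\begin{lemm}[Steinitz]\label{lemm:steinitz}
Finitely many complex numbers of modulus at most $\eta$, with sum $\sigma$, can be ordered so that all partial sums have modulus at most $|\sigma|+4\eta$.
\end{lemm}
For $\sigma=0$ the bound $2\eta$ is proved in \cite{GS}. The general case follows by subtracting the mean.

\begin{lemm}[cf.\ {\cite[Lemma 3.7.7]{BCHM}}]\label{lemm:dioph}
Let $y\in\bR_{>0}^4$ and $\eta>0$. Then $y$ is a finite sum $\sum\theta_jn_j$, where $\theta_j>0$, $\sum\theta_j<\eta$, and each $n_j\in\bZ_{>0}^4$ lies within $\eta$ of the line $\bR y$.
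\end{lemm}
\begin{proof}
For any $q_0$, the multiples $qy$ with $q\ge q_0$ are dense in a closed subgroup of $\bR^4/\bZ^4$. So the small vectors $qy-n$, with $n\in\bZ^4$, are dense in a neighborhood of zero in its Lie algebra. Some convex combination $\sum\mu_j(q_jy-n_j)$ of them therefore vanishes. Take $\theta_j=\mu_j/\sum\mu_iq_i$, with $q_0$ large.
\end{proof}

Let $\Lambda=H^2(S,\bZ)$, let $\Omega$ be a nonzero holomorphic two-form, and let $\Pi\subset\Lambda_\bR$ be the plane spanned by the real and imaginary parts of its class. Put $G=\SO(\Lambda_\bR)^\circ$ and $\Gamma=G\cap{\rm O}(\Lambda)$. For a ray $\ell$ on the boundary of the positive cone of $\Pi^\perp=H^{1,1}(S,\bR)$, let $U_\ell$ be the unipotent radical of its stabilizer in $\SO(\Pi^\perp)^\circ$.

We need the following form of Ratner's theorem (\cite{Ra}, \cite[\S3]{Sh}). For a connected unipotent subgroup $U\subset G$, the closure of $\Gamma U$ is $\Gamma G_U$, where $G_U$ is the identity component of the real points of the smallest $\bQ$-subgroup containing $U$. Hence $(\Gamma\cap G_U)U$ is dense in $G_U$.

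\begin{prop}[cf.\ \cite{Ver}]\label{prop:ratner}
Suppose that $S$ has Picard rank at most $19$. There is a sublattice $\Lambda'$, equal to $\Lambda$ or to $v^\perp$ for a primitive $v\in\Lambda\cap\Pi$, such that $(\Gamma\cap G')U_\ell$ is dense in $G'=\SO(\Lambda'_\bR)^\circ$ for a dense set of rays $\ell$.
\end{prop}
\begin{proof}
The groups $U_\ell$ generate $\SO(\Pi^\perp)^\circ$. A $\bQ$-subgroup not containing the latter contains $U_\ell$ only for $\ell$ in a proper algebraic subset of the sphere of rays. There are countably many $\bQ$-subgroups. So for a dense set of $\ell$, the Lie algebra of $G_{U_\ell}$ is the Lie algebra $\mathfrak g$ of the smallest $\bQ$-subgroup containing $\SO(\Pi^\perp)^\circ$.

As a module over $\mathfrak{so}(\Pi^\perp)$, the algebra $\mathfrak g$ is the sum of $\mathfrak{so}(\Pi^\perp)$, of $\Pi'\otimes\Pi^\perp$ for a subspace $\Pi'\subset\Pi$, and possibly of $\mathfrak{so}(\Pi)$. If $\Pi'=0$, then $\Pi$ is the space of invariants of $[\mathfrak g,\mathfrak g]$, so it is rational and the Picard rank is $20$. If $\Pi'$ is a line, then $\mathfrak g=\mathfrak{so}(\Pi'\oplus\Pi^\perp)$, and its invariants form a rational line $\bR v\subset\Pi$. If $\Pi'=\Pi$, then $\mathfrak g=\mathfrak{so}(\Lambda_\bR)$.
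\end{proof}

In Picard rank $20$ we put $\Lambda'=\Lambda$ and $G'=G$, and use the following instead.

\begin{theo}[Inose \cite{In}; see also \cite{Ma}]\label{theo:inose}
If two K3 surfaces of Picard rank $20$ have transcendental lattices that are isometric over $\bQ$, then each admits a dominant rational map to the other.
\end{theo}
Indeed, each dominates and is dominated by the Kummer surface of a product of elliptic curves with complex multiplication by the same field.

\section{Deformation results for discs}\label{sect:glue}

In this section $(S,\Omega)$ need not be projective. We identify $H_2$ with $H^2$ and put
$$\per(\beta)=-\frac1{2\pi i}\int_\beta\Omega .$$
Let $z$ be an affine coordinate on $\bP^1$, and $(z,p)$ the coordinates of the covector $p\,dz$. A {\em chart} is a holomorphic map $\Theta$ from an open subset of $T^*\bP^1$ to $S$ with $\Theta^*\Omega=dp\wedge dz$. It need not be injective. The {\em graph} of a function $a$ is the map $z\mapsto\Theta(z,a(z))$.

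A {\em port} is a disc $D=\{|z-c|<2\varrho\}$. Its {\em hole} is $\{|z-c|\le\varrho\}$, and the rest is its {\em collar}. Let $E^+(D)$ be the space of bounded holomorphic functions on $D$. Let $E^-(D)$ be the space of bounded holomorphic functions outside the hole that vanish at $\infty$. Both carry the supremum norm, and $\cB(\rho)$ is the open ball of radius $\rho$ about $0$ in $E^+(D)$. The {\em residue} of an element of $E^-(D)$ is its coefficient of $1/(z-c)$. Radii are always so small that the graphs considered are defined.

A {\em plug} at $D$ is a bounded holomorphic map $\Psi$ from a ball in $E^+(D)$ to $E^-(D)$, together with a holomorphic family of holomorphic maps $u_a:\Delta_a\ra S$ parametrized by that ball. Here $\Delta_a$ is a disc having the collar as its outer end, and on the collar $u_a$ is the graph of $a+\Psi(a)$. We write $\|\Psi\|=\sup_a\|\Psi(a)\|$. The {\em trivial} plug has $\Psi=0$, with $u_a$ the graph of $a$.

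A {\em body} consists of a port $D_\infty$, a chart, and a plug $\Psi_\infty$ at $D_\infty$. The chart is defined on a fiberwise convex neighborhood of the zero section over the complement of the disc of radius $\varrho/8$ concentric with $D_\infty$. Ports on a body are always pairwise disjoint.

The {\em class} of a plug is obtained by closing up $\Delta_a$ with the graph of a smooth one-form, over the complement of the port if $D=D_\infty$ and over the port otherwise. The class of a body is that of $\Psi_\infty$. A plug has {\em type} $\beta$ if $\beta$ is its class plus an effective class, possibly zero. By Stokes' theorem, the residue of $\Psi(a)$ equals $\per(\beta)$ for all $a$. We call it the {\em flux}.

Let $\Theta,\Theta'$ be charts, and $D,D'$ ports of the same radius with centers $c,c'$. A {\em crossing} is a holomorphic map $T$ to $T^*\bC$, defined near $\overline{D'}\times\{0\}$, such that $\Theta'=\Theta\circ T$, $T(c',0)=(c,0)$, and $z\mapsto T(z,0)$ is transverse to $\{p=0\}$ at $c'$.

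\begin{lemm}\label{lemm:neck}
Given a crossing, there are constants $\rho\in(0,\frac12]$ and $K$, and holomorphic maps $N(a,a',\delta)\in E^-(D)$ and $N'(a,a',\delta)\in E^-(D')$, defined for $a\in E^+(D)$, $a'\in E^+(D')$ and $\delta\in\bC$ of norm less than $2\rho$, with the following properties.
\begin{enumerate}
\item Their residues are $-\delta$ and $\delta$, and
$$\Big\|N+\frac{\delta}{z-c}\Big\|+\Big\|N'-\frac{\delta}{z-c'}\Big\|\le K|\delta|\,(\|a\|+\|a'\|+|\delta|).$$
\item For $\delta\ne0$, the graphs of $a+N$ and $a'+N'$ over the collars are the two ends of a holomorphic annulus in $S$, the {\em neck}, which varies holomorphically.
\item Attach to the neck the complement in $\bP^1$ of one of the holes. If $w$ is holomorphic and univalent on the result, and $w=1/z+O(z^{-2})$ at $\infty$, then $|w|+|dw/dz|\le K|\delta|^{-8}$ on the middle circle of the other collar.
\end{enumerate}
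For transition maps $T_t$ converging uniformly to $T$, the same holds for small $t$ with uniform $\rho$ and $K$, and with an extra error $o(1)|\delta|$ in {\rm (1)}.
\end{lemm}
\begin{proof}
Take $c=c'=0$. We look for bounded holomorphic maps $U,U'$ from $\{|\zeta|<\varrho/2\}$ to $\bC^2$, with $U'(0)=0$, and bounded holomorphic functions $x,y,x',y'$ on $\{|\zeta|>\varrho/4\}$, with $y(\infty)=y'(\infty)=0$. On $\varrho/4<|\zeta|<\varrho/2$ they should satisfy
\begin{align*}
U(\zeta)+U'(\tau/\zeta)&=\big(\zeta+x,\ a(\zeta+x)+y\big),\\
U(\tau/\zeta)+U'(\zeta)&=T\big(\zeta+x',\ a'(\zeta+x')+y'\big).
\end{align*}
These equations are holomorphic in the unknowns and in the parameters $(a,a',\tau,T)$. For $a=a'=\tau=0$ a solution is $U=(\zeta,0)$, $U'=T(\zeta,0)$, with the other unknowns zero. The linearization there has the two components
$$\dot U-(\dot x,\dot y),\qquad W-DT(\zeta,0)(\dot x',\dot y'),\qquad\text{where } W=\dot U(0)+\dot U'.$$
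Prescribe both, and also the constants $\dot x(\infty)$ and $\dot x'(\infty)$. After multiplying the second by $DT(\zeta,0)^{-1}$, Laurent decomposition determines all the terms uniquely. The condition $W(0)=\dot U(0)$ then determines the two constants uniquely, by transversality. So the implicit function theorem applies.

The map $z=\zeta+x(\zeta)$ is univalent on $|\zeta|>\varrho/3$, and we let $N$ be $y$ as a function of $z$. Define $N'$ likewise. The neck is the map $U(\zeta)+U'(\zeta')$ on $\{\zeta\zeta'=\tau\}$, composed with $\Theta$ and continued by the two graphs. It lies in the domain of $\Theta$, because $\zeta$ or $\zeta'$ has modulus at most $|\tau|^{1/2}$. Integrate $p\,dz$ around the neck. Since $T^*(p\,dz)-p\,dz$ is exact, the residues of $N$ and $N'$ are opposite.

For $\tau=0$, the solution has $y=y'=0$, while $x,x'$ are the constants locating the intersection of the graphs of $a$ and $a'$. So $N$ and $N'$ are divisible by $\tau$. Differentiating the equations in $\tau$ at the base point shows that $\partial_\tau N$ and $\partial_\tau N'$ are multiples of $1/z$, nonzero by transversality. We may therefore replace the parameter $\tau$ by the residue $\delta$ of $N'$, with $|\tau|\asymp|\delta|$. This proves (1) and (2), also for $T_t$.

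For (3), say the complement of the hole of $D$ is attached. On the annulus $4|\tau|/\varrho\le|\zeta|\le\varrho/4$, Koebe's theorem gives $|w_{\zeta\zeta}/w_\zeta|\le8/|\zeta|$. So $|w_\zeta|$ grows by a factor $O(|\tau|^{-8})$ across it. The rest of the way from $\infty$ to the other collar is covered by boundedly many coordinate discs of definite size, each contributing a bounded factor.
\end{proof}

\begin{lemm}\label{lemm:body}
Let $(S_t,\Omega_t)$ be a deformation of $(S_0,\Omega_0)$. Let $\Theta:T^*\bP^1\ra S_0$ be a chart whose zero section has class $\beta$, and fix a port $D_\infty$. For small $t$ there is a body in $S_t$ of class $\beta$ with the following properties. Its chart is defined on any prescribed bounded set over the complement of the small disc in $D_\infty$, and converges there to $\Theta$. Its plug $\Psi_\infty$ has norm $o(1)$ on a ball $\cB(\rho)$ depending only on $D_\infty$.
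\end{lemm}
\begin{proof}
Cover $\bP^1$ by $D_\infty$ and the complement of a small disc about its center. Over either disc, $T^*\bP^1$ is a Stein manifold $Y$. By \cite{Siu}, the submanifold $\{(y,\Theta(y))\}$ has a Stein neighborhood in the product of $Y$ with the total space of the Kuranishi family. There the coordinate vector fields of the base lift to vector fields with no component along $Y$. Their flows deform $\Theta$, on any relatively compact set, to maps into $S_t$. Such a map pulls $\Omega_t$ back to $g\,dp\wedge dz$ with $g\to1$, and replacing $p$ by $\int_0^pg\,dp$ makes it a chart.

The two charts differ over the overlap by a transition map $T_t\to{\rm id}$. Solve
$$T_t(U(\zeta))=\big(\zeta+x,\ a(\zeta+x)+y\big),\qquad x(\infty)=y(\infty)=0,$$
as in Lemma~\ref{lemm:neck}. The linearization is Laurent decomposition, and $y=0$ when $T_t={\rm id}$. Let $\Psi_\infty(a)$ be $y$ as a function of $\zeta+x$.
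\end{proof}

\begin{lemm}\label{lemm:fill}
Let $D_i$ be disjoint ports and $\Psi_i:\cB(\rho)\ra E^-(D_i)$ holomorphic maps with $s=\sum\|\Psi_i\|<\rho/4$. Let $h$ be holomorphic on the ports, with $\|h\|<\rho/4$. Then the system
\begin{equation}\label{eqn:fill}
\pi_i=\Psi_i\Big(h+\sum_{j\ne i}\pi_j\Big)
\end{equation}
has a unique solution, which is holomorphic in $h$ and in any parameters. Suppose the $\Psi_i$ are plugs on a body, including $\Psi_\infty$, with total flux zero. Then the solution for $h=0$ defines a holomorphic map $\bP^1\ra S$ whose class is the sum of the classes of the plugs.
\end{lemm}
\begin{proof}
By Cauchy's estimate, the right side is a contraction of the set $\sum\|\pi_i\|\le s$, with ratio $2s/\rho$. If the total flux is zero, the form $\sum\pi_i\,dz$ is holomorphic outside the holes, including at $\infty$. Its graph agrees on each collar with a disc of the corresponding plug.
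\end{proof}

Our basic operation turns a body with plugs into a new plug. Suppose the plugs have total type $\beta$, total flux $\delta$ and small total norm $s$. Suppose a further port $D$ of the body has a crossing with a port $D'$. For $a'\in\cB(\rho)\subset E^+(D')$, add the map $a\mapsto N(a,a',\delta)$ at $D$ to the system (\ref{eqn:fill}), with $h=0$. The total residue is now zero. Let $a(a')$ be the argument of this map in the solution, and put
$$\Psi'(a')=N'(a(a'),a',\delta).$$
If $\delta\neq 0$, the body, its plugs and the neck form a disc, so $\Psi'$ is a plug at $D'$ of type $\beta$. If $\delta=0$, we take the trivial plug. It has type $\beta$, because $\beta$ is then effective by Lemma~\ref{lemm:fill}. We say that $\Psi'$ is {\em grown} through the crossing, which can be done in either direction. It satisfies $\|\Psi'\|=O(|\delta|)$ and
\begin{equation}\label{eqn:grow}
\Psi'(a')=\frac{\delta}{z-c'}+O\big(|\delta|(\|a'\|+s+o(1))\big).
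\end{equation}
The domain of $\Psi'$ and these constants depend only on the crossing. The other plugs only affect how small $s$ must be. So, with finitely many crossings, growth can be iterated indefinitely as long as the fluxes stay below a fixed threshold.

\section{K3 surfaces with three elliptic fibrations}\label{sect:model}

Let $M$ be the lattice with basis $F_1,F_2,F_3,O$ and products
$$F_i^2=0,\qquad F_i\cdot F_j=2\ \ (i\ne j),\qquad F_i\cdot O=1,\qquad O^2=-2.$$

\begin{lemm}\label{lemm:model}
A K3 surface $S_0$ with Picard lattice $M$ has three elliptic fibrations $\phi_i$, with irreducible fibers and a common section $O$, which together embed it in $(\bP^1)^3$.
\end{lemm}
\begin{proof}
Changing the basis by a sign and by reflections, we may assume that $\sum F_i$ is nef. The component of $O$ orthogonal to the $F_i$ has square $-11/4$. Squares in $\sum\bZ F_i$ are divisible by $4$, so a $(-2)$-class has a nonzero coefficient $k$ of $O$. Its projection to the span of the $F_i$ then has square $-2+11k^2/4>0$. Hence every $(-2)$-curve has positive degree on every $F_i$. So the $F_i$ are nef and define elliptic fibrations with irreducible fibers. The effective class $O$ is a section plus fibers, and $O^2=-2$ makes it a section.

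The map $(\phi_1,\phi_2)$ is finite of degree two. Since the $F_i$ are independent, $\phi_3$ does not factor through it. Thus $S_0$ is the normalization of a surface of tridegree $(2,2,2)$. Both have trivial dualizing sheaf, so the conductor is trivial and they are isomorphic.
\end{proof}

Fix one of the fibrations and a two-form $\Omega_0$. The smooth locus of the fibration is a group scheme with connected fibers and zero section $O$. The form $\Omega_0$ identifies its Lie algebra with $T^*\bP^1$, and is invariant under translations. So every section $B$ has a chart $B+\exp:T^*\bP^1\ra S_0$, whose image is the entire smooth locus. The class of the multiple $mB$ is
\begin{equation}\label{eqn:mB}
O+mv_B-\tfrac12m^2v_B^2F,
\end{equation}
where $F$ is the fiber and $B\mapsto v_B$ identifies the Mordell--Weil group with the negative definite lattice $\langle O,F\rangle^\perp$.

\begin{lemm}\label{lemm:betti}
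Let $B\ne O$ be a section and $W\subset\bP^1$ a nonempty open set. For all large $m$, the section $mB$ meets $O$ transversally over some point of $W$.
\end{lemm}
\begin{proof}
Shrink $W$, and let $b:W\ra\bR^2$ be the coordinates of $\log B$ in a basis of periods. Suppose $b$ is constant. By analytic continuation, no $mB$ then meets $O$ in a smooth fiber. At a singular fiber the order of contact is bounded in $m$, because multiplication by an integer is \'etale along $O$. But $mB\cdot O$ is unbounded by (\ref{eqn:mB}), a contradiction.

The differential of $b$ is the difference between the derivatives of two holomorphic sections, namely $B$ and a section with constant coordinates. So its rank is $0$ or $2$. Thus $b$ is a diffeomorphism on some disc, whose image meets $\frac1m\bZ^2$ for large $m$.
\end{proof}

Return to the surface $S$ of Theorem~\ref{thm:main}, and let $\cP=G'\cdot\Omega\subset\Lambda_\bC$. If $\Lambda'=\Lambda$, put $V=\bC$. If $\Lambda'=v^\perp$, then $\cP$ is a fixed complex multiple of the set of $v+iv'$ with $v'\in\Lambda'_\bR$ and $v'^2=v^2$. In this case the periods of $\Lambda'$, at all points of $\cP$, lie in a fixed real line, which we call $V$. Fix $e\in V$ with $|e|=1$.

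The lattice $M$ is the sum of a hyperbolic plane and an even negative definite lattice of rank two. The latter embeds primitively in $E_8(-1)$ \cite[Thm.~1.12.4]{Nik}. Primitive vectors of $\Lambda$ with the same square are equivalent, so $\Lambda'$ has the sum of a hyperbolic plane and $E_8(-1)$ as a direct summand. We may thus embed $M$ primitively in $\Lambda'$. A very general $\Omega_0\in\cP\cap M^\perp$ is the period of a marked K3 surface $S_0$ with $\Pic(S_0)=M$. Points of $\cP$ near $\Omega_0$ give deformations $(S_t,\Omega_t)$, and we write $t\to0$ for $\Omega_t\to\Omega_0$. We choose the sign of the marking so that elements of $G'$ sending $\Omega$ to $\Omega_t$ respect the positive cones.

Sections of $S_0$ give bodies in $S_t$ by Lemma~\ref{lemm:body}, and transverse intersections give crossings. We use the following ones.

\subsection*{The hub}
By (\ref{eqn:mB}) and Lemma~\ref{lemm:betti}, there are sections $B_1,\dots,B_4$ of $\phi_1$ with $B_i\cdot O\ge3$, such that the classes $L_i=O+B_i$ form a basis of $M_\bQ$, and such that each $B_i$ has two crossings with $O$, at eight distinct points in all. The $L_i$ are nef and big. The bodies $O,B_1,\dots,B_4$ form the {\em hub}.

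Call $t$ {\em balanced} if the four numbers $\per(L_i)$ span $V$ over $\bR$ and satisfy a linear relation with positive coefficients. This condition is open. Balanced parameters accumulate at $0$, since the restriction map $\cP\ra{\rm Hom}(M,V)$ is a submersion at $\Omega_0$. From now on $t$ is balanced, and $o(1)$ refers to $t\to0$.

\subsection*{Pairs}
Fix one of the fibrations, and a point $z_*\ne\infty$ of its base in some affine coordinate. Choose disjoint closed discs $Q_0,\dots,Q_3$, with $Q_0$ centered at $z_*$. Let $\cW$ be the compact family of functions $w=1/z+O(z^{-2})$ that are holomorphic and univalent outside one of $Q_0,Q_1,Q_2$. If a finite set $Z\subset Q_3$ is dense enough, then
\begin{equation}\label{eqn:span}
\Big\{y\in\bR^Z:\sum y_c=0\Big\}\ra\bC^2,\qquad y\mapsto\sum_{c\in Z}y_c\big(w(c),w(c)^2\big),
\end{equation}
is surjective for all $w\in\cW$. Otherwise, in the limit, the real part of a nontrivial combination of some $w$ and $w^2$ would be constant on $Q_3$. By compactness, these maps have uniformly bounded right inverses.

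By Lemma~\ref{lemm:betti}, some section $B$ meets $O$ transversally over interior points $c_1\in Q_1$ and $c_2\in Q_2$, over $34$ disjoint such sets $Z_1,\dots,Z_{34}$, and over one more point $c_3$. Choose small disjoint ports at all these points, a port $D_*$ at $z_*$, and a port $D_\infty$. Those at $z_*,c_1,c_2$ are taken inside $Q_0,Q_1,Q_2$. For an integer $m\ge1$, the bodies $O$ and $mB$, with these ports, form a {\em pair}.

At $t=0$ the crossings of the pair are $(z,p)\mapsto(z,p+m\log B(z))$. In the {\em rescaled} coordinate $p/m$, that is, for the form $\Omega_t/m$, they do not depend on $m$. Hence neither do the rescaled constants of Section~\ref{sect:glue}. Only the rate at which the $o(1)$ terms tend to zero depends on $m$.

\subsection*{Links}
A {\em configuration} consists of the hub and finitely many pairs. In each pair we add a crossing of $mB$ with the body $O$ of the hub, away from all other ports, and call it a {\em junction}. Lemma~\ref{lemm:betti} provides one when $m$ is large.

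A {\em link} is the following operation. Take the body $O$ of the hub, carrying the plug produced by the preceding link if there is one. It may also carry one {\em side plug}, grown through a junction. Grow through the first crossing with some $B_i$, and then back to $O$ through the second. The type of the link is $L_i$ plus the type of the side plug, and its period is the period of that class. The four links without side plug are called {\em plain}.

By Section~\ref{sect:glue}, each configuration has a threshold $\eps_0>0$ with two properties for small $t$. First, a sequence of links can be performed whenever their periods, and the partial sums of these, have modulus at most $\eps_0$. Second, a body carrying $\Psi_\infty$ and one grown plug, of flux at most $\eps_0$ in modulus, can be grown through any of its other crossings.

\begin{lemm}\label{lemm:supply}
Consider a pair in a configuration, in rescaled coordinates. There are $\rho,r_0>0$ such that the following holds for small $t$. Let $c$ be one of $c_1,c_2,c_3$ or a point of some $Z_j$, on either body. For each $\delta\in V$ with $|\delta|\le r_0$ there is a plug at $c$, defined on $\cB(\rho)$, with
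$$\Psi(a)=\frac\delta{z-c}+O\big(|\delta|(\|a\|+|\delta|)\big)+o(1)$$
and flux $\delta+o(1)$, uniformly in $\delta$. Its type lies in a finite subset of $M$ depending on $t$. The numbers $\rho,r_0$ and the implied constant are independent of $m$.
\end{lemm}
We call it the {\em standard plug} with parameter $\delta$.
\begin{proof}
Let $r_0$ be well below the rescaled threshold for the crossings of the pair, and fix an integer $q$ with $mr_0/q<\eps_0/2$. Since $t$ is balanced, $m\delta/q$ is a nonnegative combination of the unscaled periods $\per(L_i)$, with coefficients bounded in terms of $t$. Round the coefficients to integers and order the corresponding plain links by Lemma~\ref{lemm:steinitz}. Then grow through the junction, and through $c_3$. This gives a plug at $c_3$ on the body $O$ of the pair, with rescaled flux $\delta/q+o(1)$.

Now grow alternately through $c_1$ and $c_2$, placing this plug on the first $q$ copies of $O$. All fluxes have modulus at most $|\delta|+o(1)$. Pass through a bounded number of further bodies to reach the required port, and apply (\ref{eqn:grow}).
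\end{proof}

\section{Discs near a prescribed point}\label{sect:aim}

\begin{prop}\label{prop:aim}
For each pair there is $r>0$, independent of $m$ and of the rest of the configuration, such that the following holds in rescaled coordinates for small $t$. Let $|z_0-z_*|<\varrho/2$, and let $\alpha\in E^+(D_*)$ be an affine function with $\|\alpha\|<r$. For every $k\ge1$ there is a plug $\Psi_k$ on $\cB(\rho)$, grown through $c_1$ or $c_2$, such that:
\begin{enumerate}
\item its flux is $re+o(1)$, uniformly in $k,z_0,\alpha$, and its type is a sum of $k$ classes from a finite subset of $M$ depending only on $t$;
\item its disc $u_a$ contains the graph over $D_*$, on the body $O$, of a function $a_k(a)\in\cB(\rho)$, where $a_k$ is holomorphic and $2^{-k}$-Lipschitz;
\item for some $a\in\cB(r)$, the functions $a_k(a)$ and $\alpha$ have the same $1$-jet at $z_0$.
\end{enumerate}
\end{prop}
\begin{proof}
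The constants $K$ and those implied by $O(\cdot)$ are independent of $r,m,t,k,z_0$ and $\alpha$. We first choose $r$ small, and then $t$.

Start with the trivial plug $\Psi_0$ at $D_*$ and $a_0={\rm id}$, for which (2) and (3) hold. Suppose $\Psi_k$ has been constructed at a port $D$ with center $c$. Let $g(a)\in\bC^2$ be the $1$-jet of $a_k(a)-\alpha$ at $z_0$. It vanishes at some $a^*\in\cB(r)$. Write $\Aff$ for the space of affine functions of $z$.

\smallskip
{\em Step 1: the derivative of $g$.}
Complete $\Delta_a$ to a sphere by attaching the complement of the hole of $D$. Let $x\in\Delta_a$ be the point $z_0$ of the graph in (2). Let $w$ be the meromorphic function of degree one on the sphere with its pole at $x$ and with $w=1/z+O(z^{-2})$ at $\infty$. It is univalent outside the hole, so $w\in\cW$. For $b\in E^+(D)$ put
$$\lambda_w(b)=\frac1{2\pi i}\Big(\oint wb\,dz,\ \oint w^2b\,dz\Big),$$
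where we integrate over the middle circle of the collar.

Contracting the symplectic form with the variation of $u_a$ in the direction $b$ gives a holomorphic one-form $\omega_b$ on $\Delta_a$. It equals $(b+D\Psi_k(a)b)\,dz$ on the collar and $(Da_k(a)b)\,dz$ near $x$. The function $D\Psi_k(a)b$ is holomorphic outside the hole and vanishes at $\infty$, as does $w$. So its products with $w$ and $w^2$ have integral zero, and
\begin{equation}\label{eqn:res}
\lambda_w(b)=\big(\Res_x\,w\omega_b,\ \Res_x\,w^2\omega_b\big).
\end{equation}
Thus $\ker Dg(a)=\ker\lambda_w$. In the basis $1,z-c$ of $\Aff$, the matrix of $\lambda_w$ is triangular with unit diagonal, and $\|\lambda_w\|\le K$ by Koebe's theorem. Therefore the projection onto $\Aff$ along $\ker Dg(a)$,
$$P(a)=(Dg(a)|_{\Aff})^{-1}Dg(a)=(\lambda_w|_{\Aff})^{-1}\lambda_w,$$
exists, is holomorphic in $a\in\cB(\rho)$, and has norm at most $K$.

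For $c'\in Z_j$ we have $\lambda_w(1/(z-c'))=-(w(c'),w(c')^2)$. By (\ref{eqn:span}), for each $j$ and each $q\in\Aff$ there is $y\in\bR^{Z_j}$ with
\begin{equation}\label{eqn:control}
\sum y_{c'}=0,\qquad |y|\le K\|q\|,\qquad P(0)\Big(\sum_{c'\in Z_j}\frac{e\,y_{c'}}{z-c'}\Big)=q.
\end{equation}

\smallskip
{\em Step 2: a normalized equation.}
Integrate $dh=P(a-h)\,da$ along segments from $a^*$, with $h(a^*)=0$. Since $P$ is bounded, this defines a holomorphic map $h:\cB(\rho_1)\ra\Aff$, with $\rho_1$ depending only on $\rho$ and $K$. It satisfies $g(a-h(a))=0$, and differentiating this gives $Dh(a)=P(a-h(a))$. So for $\|a\|=O(r)$,
\begin{equation}\label{eqn:h}
h(a)=O(r),\qquad Dh(a)=P(0)+O(r).
\end{equation}

\smallskip
{\em Step 3: the next plug.}
On the body carrying $\Psi_k$, place a standard plug at $c_3$ that makes the total flux $re+o(1)$. Grow through a port $c_1$ or $c_2$ other than $D$. For $a'\in\cB(\rho)$, let $A(a')$ be the argument of $\Psi_k$ in the solution of (\ref{eqn:fill}). All maps in that system have norm $O(r)$. Hence $A$ has norm $O(r)$ and is $O(r)$-Lipschitz, and $h(A(0))=O(r)$.

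Now add standard plugs at the points $c'\in Z_1$, with parameters $ey_{c'}$ of sum zero and $|y|=O(r)$. They are evaluated at arguments of norm $O(r)$. The other maps in the system are $O(r)$-Lipschitz, and the flux of the neck changes by $o(1)$. So $A(0)$ changes by
$$\sum_{c'\in Z_1}\frac{e\,y_{c'}}{z-c'}+O(r|y|)+o(1).$$
Choose $y$ by (\ref{eqn:control}) with $q=-h(A(0))$. By (\ref{eqn:h}), the new value of $h(A(0))$ is $O(r\|q\|)+o(1)$. Repeat with $Z_2,\dots,Z_{34}$. In the end $h(A(0))=O(r^{35})+o(1)$, so
\begin{equation}\label{eqn:small}
\|h(A(0))\|\le r^{34}.
\end{equation}
Let $\Psi_{k+1}$ be the resulting plug, and put $a_{k+1}=a_k\circ A$. Then (1) and (2) hold. Errors in the flux do not accumulate, because the flux is reset at each stage.

\smallskip
{\em Step 4: a lower bound.}
Let $b'\in\Aff$, $b=DA(0)b'$ and $q=P(A(0))b$. We claim that
\begin{equation}\label{eqn:lower}
\|b'\|\le Kr^{-16}\|q\|.
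\end{equation}
Apply Step 1 to $\Psi_{k+1}$ at $a'=0$, and call the meromorphic function $\tilde w$. The form $\omega_{b'}$ restricts to $\omega_b$ on the disc of $\Psi_k$. Since $b-q\in\ker Dg(A(0))$, the forms $\omega_b$ and $\omega_q$ have the same $1$-jet at $x$. So (\ref{eqn:res}) gives
$$\lambda_{\tilde w}(b')=\frac1{2\pi i}\Big(\oint\tilde w\,\omega_q,\ \oint\tilde w^2\omega_q\Big),$$
with integrals over the middle circle of the collar of $D$. There $\omega_q=O(\|q\|)\,dz$. Also $|\tilde w|\le Kr^{-8}$ there, by Lemma~\ref{lemm:neck}(3) and Koebe's theorem on the body minus its holes. As $\|b'\|\le K|\lambda_{\tilde w}(b')|$, the claim follows.

\smallskip
{\em Step 5: a new zero.}
Let $H$ be the restriction of $h\circ A$ to $\Aff\cap\cB(\rho)$. It is a bounded holomorphic map between spaces of dimension two. By (\ref{eqn:small}),
$$DH(0)=P(A(0))DA(0)+O(r^{34}),$$
so $\|DH(0)^{-1}\|\le Kr^{-16}$ by (\ref{eqn:lower}). The map $a'\mapsto a'-DH(0)^{-1}H(a')$ moves $0$ by $O(r^{18})$, and is $O(r)$-Lipschitz on the ball of radius $r^{17}$. It therefore has a fixed point $a'$ in that ball. Then $h(A(a'))=0$, so $g(A(a'))=0$. This is (3) for $k+1$.
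\end{proof}

By (2) and (3), the $1$-jet of $a_k(a)$ at $z_0$ is within $O(2^{-k})$ of that of $\alpha$ for {\em every} $a\in\cB(\rho)$. So the accuracy does not depend on what the plug is later attached to.

\begin{prop}\label{prop:links}
There are a configuration, with threshold $\eps_0=100\eps_1$, and a nonempty open set $\cU$ of balanced parameters, such that the following holds for $t\in\cU$. The periods of the bodies have modulus less than $\eps_1/10$. For each $\xi\in\bP(T_{S_t})$ and $k\ge1$ there is a link such that:
\begin{enumerate}
\item its period is within $\eps_1/2$ of $\eps_1e$;
\item its type lies in $M$ and has norm $O(k)$;
\item every disc of its side plug has a tangent line within $O(2^{-k})$ of $\xi$.
\end{enumerate}
The implied constants depend on $t$, but not on $\xi$ or $k$.
\end{prop}
\begin{proof}
Let $\xi\in\bP(T_{S_0})$. By Lemma~\ref{lemm:model}, some $d\phi_i$ is nonzero on $\xi$. So $\xi$ is tangent, at some point $z_*$, to the graph of an affine function in the chart $\exp$ of $\phi_i$. Choose a pair at $z_*$. For large $m$ this function has rescaled norm less than $r/2$, because $r$ does not depend on $m$. The same pair then serves, with $|z_0-z_*|<\varrho/4$, for all lines near $\xi$. By compactness finitely many pairs cover $\bP(T_{S_0})$. Increase the integers $m$ so that junctions exist. For small $t$, every line in $\bP(T_{S_t})$ is represented by data $(z_0,\alpha)$ as in Proposition~\ref{prop:aim} for one of the pairs.

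We may assume that $\eps_0$ is smaller than each $r$. Put $\Psi_k$ on its body, together with a standard plug that makes the total unscaled flux $\eps_1e+o(1)$. Grow once or twice within the pair to reach the body $mB$, and then through the junction. Use the result as the side plug of a link through $B_1$. Finally, let $\cU$ be the set of balanced parameters in a small neighborhood of $0$.
\end{proof}

We fix this configuration and $\cU$.

\section{Cancelling periods}\label{sect:close}

To close up a sequence of links, the total period must be exactly zero. In the next two lemmas $S$ has Picard rank at most $19$. A {\em presentation} is an isomorphism $(S,\Omega)\simeq(S_t,\Omega_t)$ with $t\in\cU$. It carries the configuration and the lattice $M$ over to $S$. A {\em balanced class} of the presentation is a class $\sum y_iL_i\in H^2(S,\bR)$ with period zero and all $y_i>0$.

\begin{lemm}\label{lemm:cone}
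Presentations exist, and their balanced classes together generate $H^{1,1}(S,\bR)/\Pic(S)_\bR$ as a convex cone.
\end{lemm}
\begin{proof}
Let $\ell=\bR_{>0}x$ be a ray as in Proposition~\ref{prop:ratner}. Choose $g\in G'$ with $g\Omega\in\cU$, outside the null set $(\Gamma\cap G')U_\ell$. There are $\gamma_j\in\Gamma\cap G'$ and $u_j\in U_\ell$ with $\gamma_ju_j\to g$, and necessarily $u_j\to\infty$. Since $u_j$ fixes $\Omega$, we have $\gamma_j\Omega\in\cU$ for large $j$. By the Torelli theorem, $\gamma_j$ is induced by a presentation after composition with reflections in $(-2)$-classes of $\Pic(S)$. These reflections act trivially modulo $\Pic(S)$.

Choose $\kappa_j=\sum y_iL_i$ orthogonal to $\gamma_j\Omega$, with $y_i>0$ and $\sum y_i=1$. The $L_i$ are nef and big on $S_0$. So the classes $\kappa_j'=(\gamma_ju_j)^{-1}\kappa_j$ stay in a compact subset of the open positive cone of $S$. Each $u_j$ is given by a vector $b_j$ in a fixed negative definite complement to $x$ in $x^\perp\cap\Pi^\perp$, with $b_j\to\infty$, and
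$$\gamma_j^{-1}\kappa_j=u_j\kappa'_j=\kappa'_j+(\kappa'_j\cdot x)b_j-(\kappa'_j\cdot b_j)x-\tfrac12b_j^2(\kappa'_j\cdot x)x.$$
The last term dominates, so these classes converge in direction to $\ell$.

The rays $\ell$ are dense in the boundary of the positive cone. This boundary maps onto $H^{1,1}(S,\bR)/\Pic(S)_\bR$, since $\Pic(S)$ contains $f$. So our convex cone is dense, and hence is the whole space.
\end{proof}

\begin{lemm}\label{lemm:connect}
Fix two presentations, and mark the classes of the second with primes. There are $\eta>0$ and a finite set $E\subset M$ with the following property. Let $\beta=\sum n_iL_i'$, with $n_i\in\bZ_{>0}$ and $|\per(\beta)|<\eta$. Then the first presentation has a link of type $\beta+\gamma$, for some $\gamma\in E$, whose period has modulus at most $2\eps_1$.
\end{lemm}
\begin{proof}
If this fails, there is a sequence $\beta_\nu$, with $\delta_\nu=\per(\beta_\nu)\to0$, such that none of the first $\nu$ elements of $M$ works for $\beta_\nu$. So it suffices to find one $\gamma$ that works along a subsequence. We use unscaled coordinates.

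In the second presentation, order the plain links making up $\beta_\nu$ by Lemma~\ref{lemm:steinitz}, and perform them, omitting the last neck. We are left with a body whose plugs have total type $\beta_\nu$. We may assume it is the same body for all $\nu$. Let $\alpha_\nu(h)=\sum\pi_i$ be the sum of the solution of (\ref{eqn:fill}) for these plugs. It is uniformly bounded, and holomorphic in $h$ on a fixed ball. Along a subsequence, $\alpha_\nu(0)$ converges locally uniformly outside the holes to a function $\alpha$. Choose a point $x\in S$ on the graph of $\alpha$, over a finite point outside the closed ports, and a line $\xi$ at $x$ transverse to that graph.

Apply Proposition~\ref{prop:links} to $\xi$ in the first presentation. Along a subsequence, the functions $a_k(0)$ of Proposition~\ref{prop:aim} converge locally uniformly on $D_*$ to a function $\alpha_*$. Its graph passes through $x$ at $z_0$, with tangent $\xi$. Translate the two charts by $\alpha$ and $\alpha_*$. They then have a crossing at $x$, between a small port $D$ in the second presentation and a small port $D'$ at $z_0$ inside the hole of $D_*$. Let $\rho',N,N'$ be given by Lemma~\ref{lemm:neck} for this crossing.

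For $a\in E^+(D')$ with $\|a-\alpha_*\|<\rho'$, consider the equation
$$\pi=N\big(\alpha_\nu(\pi)-\alpha,\ a-\alpha_*,\ \delta_\nu\big),\qquad\pi\in E^-(D).$$
For large $\nu$, the right side is defined on a fixed small ball and has norm $O(|\delta_\nu|)$, so it is a contraction. As in the growth operation, the corresponding value of $N'$ defines a plug $\Phi_\nu$ at $D'$. It has type $\beta_\nu$ and norm $O(|\delta_\nu|)$, and its domain is the ball of radius $\rho'$ about $\alpha_*$.

Fix $k$ so that all values of $a_k$ are within $\rho'/4$ of $\alpha_*$ on $D'$. Let $\gamma$ be the type of the corresponding link. Its side plug is obtained from $\Psi_0=0$ by finitely many growth steps. Repeat these steps, with the same standard plugs, replacing $\Psi_0$ by a constant $\pi\in E^-(D')\subset E^-(D_*)$. The residue of $\pi$ is added to the flux at each step. For $\pi$ in a small ball the equations remain solvable. The argument $\tilde a(a,\pi)$ at $D_*$ is bounded and holomorphic in $\pi$ and in the argument $a$ of the side plug. After shrinking the ball, it stays within $\rho'/2$ of $\alpha_*$ on $D'$, by Cauchy's estimate. So for large $\nu$ the equation
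$$\pi=\Phi_\nu(\tilde a(a,\pi))$$
is again solved by contraction, holomorphically in $a$. Filling the hole of $D'$ with the disc of $\Phi_\nu$ gives a side plug. The resulting link has type $\beta_\nu+\gamma$, and its period has modulus at most $\frac32\eps_1+|\delta_\nu|$.
\end{proof}

\begin{prop}\label{prop:close}
Let $t\in\cU$. Suppose that $S_t$ has Picard rank $20$, or that it comes from a presentation. Then there is a finite set $\mathcal L$ of links on $S_t$, with periods of modulus at most $2\eps_1$, such that each of the numbers $\pm\per(L_i)$ is a sum of periods of links in $\mathcal L$.
\end{prop}
\begin{proof}
It suffices to find such links, including the four plain ones, with a combination of their types that has positive real coefficients and lies in $\Pic(S_t)_\bR$. Indeed, this is a rational linear condition on the coefficients, so they can then be chosen to be positive integers. Removing one plain link from the combination leaves the period $-\per(L_i)$.

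Let $\kappa_0=\sum y_iL_i$ have period zero, with all $y_i>0$. In Picard rank $20$ it lies in $\Pic(S_t)_\bR$, and we are done. Otherwise, Lemma~\ref{lemm:cone} gives balanced classes $\kappa_1,\dots,\kappa_J$ of other presentations with $\sum_{j=0}^J\kappa_j\in\Pic(S)_\bR$. Apply Lemma~\ref{lemm:connect} to each of these presentations, and then Lemma~\ref{lemm:dioph} to each $\kappa_j$ with $j\ge1$. We get
$$\kappa_1+\dots+\kappa_J=\sum\theta_l\beta_l,\qquad\theta_l>0,$$
with $\sum\theta_l$ as small as we like. Each $\beta_l+\gamma_l$ is the type of a link, where $\gamma_l$ lies in a fixed finite subset of $M$. Now
$$\Big(\kappa_0-\sum\theta_l\gamma_l\Big)+\sum\theta_l(\beta_l+\gamma_l)\in\Pic(S)_\bR.$$
When $\sum\theta_l$ is small, the first term is still a positive combination of the basis $L_i$.
\end{proof}

\section{Proof of the Main Theorem}

It remains to prove Theorem~\ref{thm:main}(a). We first prove it for a surface $S_t$ as in Proposition~\ref{prop:close}. Constants may now depend on $t$.

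For each $\xi_j$ take the link of Proposition~\ref{prop:links}, with $k=O(\log1/\eps)$ so large that the error in (3) is less than $\eps$. Repeat each of these links as many times as the index of $\sum\bZ L_i$ in $M$. The total type is then an integer combination of the $L_i$, with coefficients $O(nk)$. So we can add $O(nk)$ links from $\mathcal L$ to make the total period zero. By Lemma~\ref{lemm:steinitz}, this block of links can be ordered with partial sums of modulus at most $8\eps_1$.

Some plain link has nonzero period. Precede the block by copies of it, with total period $\sigma$ satisfying $10\eps_1\le|\sigma|\le12\eps_1$. Follow the block by a fixed collection of links from $\mathcal L$ with total period $-\sigma$, again ordered by Lemma~\ref{lemm:steinitz}. All partial sums of the whole sequence have modulus at most $32\eps_1<\eps_0$, so it can be performed. Within the middle block they have modulus at least $2\eps_1$. Hence no neck there has flux zero, and none of the side plugs of that block is discarded.

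Stop at the first neck after the middle block whose flux vanishes; the last neck has this property. Omitting it, we obtain from Lemma~\ref{lemm:fill} a holomorphic map $\bP^1\ra S_t$ that contains a disc of each of these side plugs. Its image is a rational curve $R$ whose lift passes within $\eps$ of every $\xi_j$. The class of $R$ plus an effective class is the total type used, which has norm $O(nk)$. So $R$ has degree $O(n\log1/\eps)$.

By Lemma~\ref{lemm:cone}, this proves the theorem in Picard rank at most $19$.

Suppose that $S$ has Picard rank $20$. Every isometry is a product of reflections, so the rational elements of $G$ are dense. Choose one, $g$, with $\Omega_t=g\Omega\in\cU$. Then $S_t$ has Picard rank $20$, so it satisfies the theorem. By Theorem~\ref{theo:inose} there is a dominant rational map $\psi:S_t\dashrightarrow S$. It sends a rational curve to a point or to a rational curve, and multiplies degrees by at most a constant.

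Resolve the induced map of the bundles of tangent lines by a smooth projective threefold $Y$, with a birational morphism $\mu:Y\ra\bP(T_{S_t})$ and a surjective morphism $\mu':Y\ra\bP(T_S)$. Let $Y_0\subset Y$ be the preimage under $\mu$ of a proper algebraic subset outside which $\mu$ is an isomorphism and $\psi$ is \'etale. We may use semialgebraic distance functions. The \L ojasiewicz inequality gives $K$ and $q$ with
\begin{equation}\label{eqn:loj}
\dist(y,y')\,\dist(y,Y_0)\le K\,\dist(\mu(y),\mu(y'))^{1/q},
\end{equation}
because the left side vanishes wherever the right side does.

We may assume that $\eps$ is small. The $\eps^4$-neighborhood of $Y_0$ has volume $O(\eps^8)$, while a ball of radius comparable to $\eps$ has volume comparable to $\eps^6$. So there are points $y_j\in Y$ with
$$\dist(\mu'(y_j),\xi_j)<\eps/2,\qquad\dist(y_j,Y_0)\ge\eps^4.$$
Choose a rational curve on $S_t$, of degree $O(n\log1/\eps)$, whose lift passes within $\eps^{9q}$ of every $\mu(y_j)$. By (\ref{eqn:loj}), this lift contains points $\mu(y_j')$ with $\dist(y_j,y_j')\le K\eps^5$. In particular $y_j'\notin Y_0$. The image of the curve under $\psi$ is therefore a rational curve whose lift contains the points $\mu'(y'_j)$, and these are within $\eps$ of the $\xi_j$. Its degree is $O(n\log1/\eps)$. \qed

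\begin{thebibliography}{BCHM}

\bibitem[Ba]{Bal} J.~Baltes, {\em Singular rational curves on elliptic K3 surfaces}, arXiv:2111.07808.

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, {\em Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem[BHT]{BHT} F.~Bogomolov, B.~Hassett, Y.~Tschinkel, {\em Constructing rational curves on K3 surfaces}, Duke Math. J. 157 (2011), 535--550.

\bibitem[BT]{BT} F.~Bogomolov, Y.~Tschinkel, {\em Density of rational points on elliptic K3 surfaces}, Asian J. Math. 4 (2000), 351--368.

\bibitem[BD]{BD} C.~Bonatti, L.~D\'{\i}az, {\em Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. 143 (1996), 357--396.

\bibitem[Ch]{Chen} X.~Chen, {\em Rational curves on K3 surfaces}, J. Algebraic Geom. 8 (1999), 245--278.

\bibitem[CGL]{CGL} X.~Chen, F.~Gounelas, C.~Liedtke, {\em Curves on K3 surfaces}, Duke Math. J. 171 (2022), 3283--3362.

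\bibitem[CL]{CL} X.~Chen, J.~D.~Lewis, {\em Density of rational curves on K3 surfaces}, Math. Ann. 356 (2013), 331--354.

\bibitem[GS]{GS} V.~S.~Grinberg, S.~V.~Sevast'yanov, {\em Value of the Steinitz constant}, Funct. Anal. Appl. 14 (1980), 125--126.

\bibitem[Hu]{Huy} D.~Huybrechts, {\em Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[In]{In} H.~Inose, {\em Defining equations of singular K3 surfaces and a notion of isogeny}, Proc. Int. Symp. on Algebraic Geometry (Kyoto, 1977), Kinokuniya, 1978, 495--502.

\bibitem[LL]{LL} J.~Li, C.~Liedtke, {\em Rational curves on K3 surfaces}, Invent. Math. 188 (2012), 713--727.

\bibitem[Ma]{Ma} S.~Ma, {\em On K3 surfaces which dominate Kummer surfaces}, Proc. Amer. Math. Soc. 141 (2013), 131--137.

\bibitem[MM]{MM} S.~Mori, S.~Mukai, {\em The uniruledness of the moduli space of curves of genus 11}, Lecture Notes in Math. 1016, Springer, 1983, 334--353.

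\bibitem[Ni]{Nik} V.~V.~Nikulin, {\em Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980), 103--167.

\bibitem[Ra]{Ra} M.~Ratner, {\em Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991), 235--280.

\bibitem[Sh]{Sh} N.~A.~Shah, {\em Uniformly distributed orbits of certain flows on homogeneous spaces}, Math. Ann. 289 (1991), 315--334.

\bibitem[Si]{Siu} Y.-T.~Siu, {\em Every Stein subvariety admits a Stein neighborhood}, Invent. Math. 38 (1976), 89--100.

\bibitem[Tr]{Tr} M.~Traizet, {\em Opening infinitely many nodes}, J. Reine Angew. Math. 684 (2013), 165--186.

\bibitem[Ve]{Ver} M.~Verbitsky, {\em Ergodic complex structures on hyperk\"ahler manifolds}, Acta Math. 215 (2015), 161--182; erratum, arXiv:1708.05802.

\bibitem[XZ]{XZ} S.-Y.~Xie, S.~Zhao, {\em Periods of Oka K3 surfaces are dense}, arXiv:2608.24392.

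\end{thebibliography}

\end{document}
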